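\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\setminus}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
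\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\TOP}{TOP}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Stable pseudo-isotopies of non-simply connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Quinn, whose proof was completed by Gabai, Gay, Hartman, Krushkal and Powell, smooth pseudo-isotopies of compact simply connected 4-manifolds are stably trivial. We extend this to every fundamental group. In both the smooth and the topological category, the Hatcher--Wagoner invariants classify pseudo-isotopies of compact 4-manifolds up to stabilisation by $S^2\times S^2$. We deduce that the same invariants classify smooth pseudo-isotopies of 5-manifolds, without stabilisation. We also show that topologically isotopic diffeomorphisms of a closed 4-manifold need not be stably smoothly isotopic, answering a question of Orson, Powell and Randal-Williams.
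\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected manifold, smooth or topological, with fundamental group $\pi$, and put $I=[0,1]$. We write $C(X)$ for the group of \emph{pseudo-isotopies} of $X$: automorphisms of $X\times I$ that are the identity near $(X\times\{0\})\cup(\partial X\times I)$. Put $P(X):=\pi_0C(X)$. Crossing with an interval and rearranging corners defines the \emph{suspension} $P(X)\to P(X\times I)$, and hence a homomorphism
\[s\colon P(X)\longrightarrow \cP(X):=\colim_k P(X\times I^k).\]

The group $\cP(X)$ depends only on the homotopy type of $X$, and it is the same in the two categories~\cite{BL,BLR}. Cerf~\cite{Cerf} showed that it vanishes if $\pi$ is trivial. In general, Hatcher--Wagoner~\cite{HW} and Igusa~\cite{Igusa} placed it in an exact sequence
\begin{equation}\label{eq:HW}
K_3(\Z\pi)\longrightarrow \Wh_1^+(\pi;\Z/2\oplus\pi_2X)\longrightarrow\cP(X)\xrightarrow{\ \Sigma\ }\Wh_2(\pi)\longrightarrow0 .
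\end{equation}
The two \emph{Hatcher--Wagoner invariants} of a pseudo-isotopy $F$ are $\Sigma(F)$ and, when this is zero, the class $\Theta(F)$ in the cokernel of the first map. Both vanish exactly when $s(F)=0$. The same authors proved that $s$ is an isomorphism in dimensions at least six. This article deals with dimensions four and five.

\subsection{Stable isotopy}

Let $M$ be a compact connected 4-manifold, and let $M_g$ be $M\#^g(S^2\times S^2)$ with an open ball removed. After an isotopy, a pseudo-isotopy $F$ of $M$ is supported in $M_0\times I$. It then extends by the identity to each $M_g$, and to $M\#^g(S^2\times S^2)$. We say that $F$ is \emph{stably isotopic to the identity} if one of these extensions is isotopic to the identity. Define
\[P_\infty(M):=\colim_g P(M_g),\qquad \cP_\infty(M):=\colim_g\cP(M_g).\]
The second group is the direct sum of $\cP(M)$ and countably many copies of $\Z\pi/\Z$, by Lemma~\ref{lem:Ktheory}.

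Quinn~\cite{Quinn86} stated that $P_\infty(M)$ is trivial when $M$ is smooth and simply connected. Gabai, Gay, Hartman, Krushkal and Powell~\cite[Theorem~1.1]{GGHKP} found a gap in his proof and repaired it. Our main result removes the hypothesis on the fundamental group.

\begin{theorem}\label{thm:smooth}
For every compact connected smooth 4-manifold $M$, suspension is an isomorphism $s\colon P_\infty(M)\to\cP_\infty(M)$. In particular, a smooth pseudo-isotopy of $M$ is stably isotopic to the identity if and only if its Hatcher--Wagoner invariants vanish.
\end{theorem}

The second statement follows from the first because $\cP(M)\cong\cP(M_0)$ injects into $\cP(M_g)\cong\cP(M\#^gS^2\times S^2)$.

The surjectivity of $s$ is due to Singh~\cite[Theorems~D and~E]{Singh}, who realised all values of $\Sigma$ and $\Theta$ after stabilisation. The new assertion is injectivity. The closest earlier result is Gabai's theorem~\cite[Theorem~2.5]{Gabai}: if $\Sigma(F)=0$, then the diffeomorphism $F|_{M\times\{1\}}$ is stably isotopic to the identity. That theorem does not trivialise $F$ itself.

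\begin{remark}
Our proof does not use the simply connected case. It therefore gives a new proof of that case, and so of Quinn's corollary that $\pi_4(\TOP(4)/\OO(4))=0$.
\end{remark}

\begin{remark}
One cannot dispense with the stabilisation. This follows from work of Ruberman~\cite{Ruberman} in the simply connected smooth case, and from a recent preprint of Kang--Park--Taniguchi~\cite{KPT} even for $S^4$. In the topological category it follows from the examples of Budney--Gabai~\cite{BG} on $S^1\times D^3$. We do not bound the number of stabilisations, and we do not compute the kernel of $P(M)\to P_\infty(M)$.
\end{remark}

\subsection{Topological isotopy}

Perron~\cite{Perron} and Quinn~\cite{Quinn86} proved that $P(M)$ is trivial for a compact simply connected topological 4-manifold; see~\cite{GGHKP} for the full statement and the corrected proof. For other fundamental groups, Galvin--Nonino~\cite{GN} developed the topological Hatcher--Wagoner invariants and realised their values when $\pi$ is good. We use the Perron--Quinn theorem to prove a smoothing result, from which the topological classification follows.

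\begin{theorem}\label{thm:smoothing}
Every topological pseudo-isotopy of a compact connected smooth 4-manifold has a stabilisation that is topologically isotopic to a smooth pseudo-isotopy.
\end{theorem}

\begin{theorem}\label{thm:top}
Theorem~\ref{thm:smooth} holds in the topological category, for every compact connected topological 4-manifold.
\end{theorem}

We obtain the topological counterpart of Gabai's theorem.

\begin{corollary}\label{cor:gabai}
If $F$ is a topological pseudo-isotopy of a compact connected 4-manifold $M$ and $\Sigma(F)=0$, then $F|_{M\times\{1\}}$ is stably isotopic to the identity.
\end{corollary}

Orson, Powell and Randal-Williams asked whether topologically isotopic diffeomorphisms of a closed 4-manifold are stably smoothly isotopic~\cite[Question~1.1]{OPR}. They gave counterexamples to the analogous statement for pseudo-isotopy, and suggested that these might be upgraded. Theorem~\ref{thm:smoothing} does so.

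\begin{corollary}\label{cor:OPR}
There is a diffeomorphism of a closed smooth 4-manifold that is topologically isotopic to the identity, but none of whose stabilisations is smoothly isotopic, or even smoothly pseudo-isotopic, to the identity.
\end{corollary}

\subsection{Pseudo-isotopies in dimension five}

The classification of pseudo-isotopies of non-simply connected 5-manifolds is recorded as open in~\cite[Section~1]{GGHKP}. In the smooth category we deduce it from Theorem~\ref{thm:smooth}.

\begin{theorem}\label{thm:five}
For every compact connected smooth 5-manifold $N$, suspension is an isomorphism $s\colon P(N)\to\cP(N)$.
\end{theorem}

\subsection{The method}

The arguments of~\cite{Quinn86,GGHKP} modify finger and Whitney discs in a 4-dimensional level set. We push the spheres of a nested eye family into a 5-dimensional handlebody, where they have codimension three. This expresses a stabilisation of $F$ in terms of a loop of linked 2-discs in $M\times I$. Multiple disjunction and handle slides show that the loop matters only through the trace of a matrix, up to a subgroup on which $s$ is injective. The relations coming from $K_3$ are obtained by lifting the Steinberg group to diffeomorphisms of the handlebody.

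The framework is an unstable form of Waldhausen's manifold approach to algebraic K-theory~\cite{Wald}. Krannich~\cite{Krannich} also studied pseudo-isotopies through odd-dimensional handlebodies, in high dimensions. The interpretation of the first map in~\eqref{eq:HW} by means of a $k$-invariant goes back to Igusa, and the use of sliced smoothings in Section~\ref{sec:top} follows Perron.

\subsection*{Organisation}

Section~\ref{sec:inputs} collects the results we use, in the forms we need. Section~\ref{sec:model} introduces the loops of discs and two auxiliary constructions, and Section~\ref{sec:trace} proves the trace formula. We prove Theorem~\ref{thm:smooth} in Section~\ref{sec:proof}. Section~\ref{sec:top} contains the topological results, and Section~\ref{sec:five} the proof of Theorem~\ref{thm:five}.

\section{Nested eyes, K-theory, and disjunction}\label{sec:inputs}

Except in Section~\ref{sec:top}, we work smoothly. We round corners without comment and write $\nu$ for a tubular neighbourhood. Embeddings of discs are fixed near the boundary, and $\Emb^{\fr}$ denotes framed embeddings.

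Codimension zero embeddings induce maps on $P$, by extension by the identity. An element of $P(X)$ that is the identity on the whole of $\partial(X\times I)$ is central, since it can be squeezed into a thin collar on $X\times\{0\}$.

\subsection{Nested eyes}

Let $X$ have dimension $4$ or $5$, and suppose that $\Sigma(F)=0$. By~\cite[Chapter~VI, Proposition~3]{HW}, the 1-parameter family associated with $F$ can be deformed to a family of nested eyes of indices $2$ and $3$, with no handle slides and with independent births and deaths. We use this in the following form.

\begin{lemma}\label{lem:eyes}
Let $Z_t$, $t\in S^1$, be the bundle of $h$-cobordisms on $X$ with monodromy $F$. For some $g$ there is a fibrewise handle decomposition
\[V_t=(X\times I)\cup_{a_t}(g\text{ 2-handles}),\qquad Z_t=V_t\cup_{B_t}(g\text{ 3-handles}),\]
where $a_t$ is a loop of framed links in $X$. At $t=0$ the handles form standard cancelling pairs over disjoint balls. The monodromy of $V_t$ can be taken to be the identity near the framed spheres $B_0$, and near framed vertical arcs joining them to $X\times\{0\}$.
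\end{lemma}

\begin{proof}
At its birth and at its death, each pair of handles is a standard model over a ball in $X$. Parametrise the handles at birth, choose the framed arcs, and carry these data along the family. The $\Z\pi$-intersection numbers do not change. So just before a pair dies, its parametrisation is isotopic to the standard one, for suitable coordinates on the ball over which it then lies.

Instead of cancelling the pair, move this ball back to the place of birth, along the framed path in $X$ obtained by projecting the transported arc. This closes the family up over $S^1$. Each framed arc returns to one that is homotopic to the original, and hence isotopic to it by general position.
\end{proof}

\subsection{Algebraic K-theory}

Let $R:=\Sigma^\infty\Omega X_+$. Then $\pi_0R=\Z\pi$, and $\fm:=\pi_1R$ is the bimodule $(\Z/2\oplus\pi_2X)[\pi]$. Put
\[T(X):=\fm/\langle am-ma\mid a\in\Z\pi,\ m\in\fm\rangle.\]
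The space $B\GL(R)$ has fundamental group $\GL(\Z\pi)$. Its second homotopy group consists of the finite matrices over $\fm$, and its plus construction is a component of Waldhausen's space $A(X)$.

Let $\mathcal B$ be the covering space corresponding to the elementary subgroup $E\subseteq\GL(\Z\pi)$. Then $\pi_2A(X)=H_2(\mathcal B)$, and the trace identifies $H_0(E;\pi_2\mathcal B)$ with $T(X)$. The Hopf sequence of $\mathcal B$ therefore reads
\begin{equation}\label{eq:hopf}
H_3(E)\xrightarrow{\ \chi\ }T(X)\longrightarrow\pi_2A(X)\longrightarrow K_2(\Z\pi)\longrightarrow0 .
\end{equation}
The stable parametrised $h$-cobordism theorem~\cite{Wald,WJR} gives a natural exact sequence
\[\pi_2^s(X_+)\longrightarrow\pi_2A(X)\xrightarrow{\ \partial\ }\cP(X)\longrightarrow0 .\]
We also write $\partial$ for the composite $T(X)\to\cP(X)$. The next lemma is a known reformulation of part of~\eqref{eq:HW}.

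\begin{lemma}\label{lem:Ktheory}
\leavevmode
\begin{enumerate}
\item The kernel of $\partial\colon T(X)\to\cP(X)$ is generated by the image of $\chi$ and the elements $u\cdot1$ with $u\in\pi_2X$.
\item Let $X'=X\vee\bigvee^nS^2$. Then $\ker(\cP(X')\to\cP(X))\cong(\Z\pi/\Z)^n$, naturally in $X$, with one summand for each sphere. This kernel is the image under $\partial$ of $\ker(T(X')\to T(X))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_2^s(B\pi_+)\to K_2(\Z\pi)$ is injective. Indeed, the Dennis trace detects the quotient $H_2(\pi)$ of its source. The remaining elements map to symbols $\{-1,\pm h\}$ with $h\in\pi$, and these are detected by the ring maps $\Z\pi\to\Z$ coming from characters $\pi\to\{\pm1\}$.

Hence an element of $\pi_2^s(X_+)$ that dies in $K_2(\Z\pi)$ dies in $\pi_2^s(B\pi_+)$. By the relative Hurewicz theorem it comes from some $u\in\pi_2X$, and its image in $\pi_2A(X)$ is that of $u\cdot1$. Together with~\eqref{eq:hopf}, this proves (1).

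For (2), the retraction $X'\to X$ splits both exact sequences. So the kernel of $\pi_2A(X')\to\pi_2A(X)$ is that of $T(X')\to T(X)$, which is $(\Z\pi)^n$. The spheres contribute $\Z^n$ to $\pi_2^s(X'_+)$.
\end{proof}

\subsection{Disjunction}

Let $Q$ be a compact submanifold of a $d$-manifold $X$, built from $Q\cap\partial X$ using handles of index at most $p\le d-3$. There is a fibre sequence
\begin{equation}\label{eq:CE}
C(X\sm\nu Q)\longrightarrow C(X)\longrightarrow\CE(Q,X),
\end{equation}
whose base, the space of concordance embeddings, is connected by Hudson's theorem. Goodwillie, Krannich and Kupers~\cite[Theorem~A]{GKK} proved that suspension of $\CE(Q,X)$ is $(2d-p-5)$-connected. In particular, for $(d,p)=(4,1)$ or $(5,2)$, the group $\pi_1\CE(Q,X)$ is unchanged by any number of suspensions.

For a compact connected 4-manifold $K$ with boundary, let $K^+:=K\natural^n(S^2\times D^2)$. Attaching 3-handles along the spheres gives an embedding $K^+\to K$. Put $L(K^+):=\ker(P(K^+)\to P(K))$.

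\begin{lemma}\label{lem:L}
Suspension maps $L(K^+)$ isomorphically onto
\[\ker(\cP(K^+)\to\cP(K))\cong(\Z[\pi_1K]/\Z)^n.\]
\end{lemma}

\begin{proof}
The manifold $K^+$ is the exterior of $n$ trivial arcs $Q\subseteq K$. The inclusion $K\subseteq K^+$ splits the first map in~\eqref{eq:CE}, so $L(K^+)\cong\pi_1\CE(Q,K)$. The same holds after suspension. Now apply~\cite{GKK} and Lemma~\ref{lem:Ktheory}.
\end{proof}

We use two consequences of multiple disjunction for 2-discs in 5-manifolds. Given $n\geq2$ disjoint neat 2-discs, the embedding spaces of the sublinks form an $n$-cube. By Goodwillie--Klein~\cite[Theorem~A]{GK}, this cube is $(n-2)$-cartesian. So
\begin{equation}\label{eq:GK}
\text{for $n\ge4$ the total homotopy fibre of the cube is simply connected.}
\end{equation}
The same holds for framed embeddings.

For the second consequence, let $V$ be a compact connected 5-manifold and let $\partial_-V\subseteq\partial V$ be a codimension zero submanifold. Let $V'$ be obtained from $V$ by attaching 3-handles away from $\partial_-V$. Consider open regular neighbourhoods $O\subseteq V$ of the union of $\partial_-V$ with finitely many disjoint neat 2-discs whose boundaries lie in $\partial_-V$. Let $\Psi(O)$ be the total homotopy fibre, at the inclusion, of the square
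\[\begin{array}{ccc}\Emb(O,V)&\longrightarrow&\Emb(O,V')\\ \downarrow&&\downarrow\\ \Map(O,V)&\longrightarrow&\Map(O,V'),\end{array}\]
where all maps from $O$ are fixed on $\partial_-V$.

\begin{lemma}\label{lem:calculus}
The space $\Psi(O)$ is connected. There is a local system $\cA$ on $V\times V$ and there are surjections
\[\beta\colon H^4\big((O,\partial_-V)\times(O,\partial_-V);\cA\big)\longrightarrow\pi_1\Psi(O)\]
that commute with restriction to smaller such neighbourhoods.
\end{lemma}

\begin{proof}
We use manifold calculus. The pair $(O,\partial_-V)$ has handle dimension at most $2=5-3$, so the Taylor tower of $\Psi$ converges~\cite[Corollary~2.5 and Section~5]{GW}. Its first stage is contractible by Smale--Hirsch theory, because $TV$ is the restriction of $TV'$.

For $k\ge2$, the $k$th layer is a space of sections over the space of unordered $k$-point configurations in $O$~\cite[Sections~9--10]{Weiss}. The sections are trivial near the fat diagonal and near $\partial_-V$. Relative to these, the base has homotopy dimension at most $2k$.

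The fibre is the total homotopy fibre of a strongly cocartesian $k$-cube, in which $k-1$ directions remove a point and one direction removes the 3-handles. The corresponding inclusions are 4-connected and 2-connected, respectively. By the higher Blakers--Massey theorem the cube is $(3k-1)$-cartesian, so the fibre is $(3k-2)$-connected. Thus the $k$th layer is $(k-2)$-connected.

It follows that $\Psi(O)$ is connected and that $\pi_1\Psi(O)$ is the fundamental group of the second layer. By obstruction theory this is the fourth relative cohomology group of the unordered configuration space, with coefficients in $\pi_5$ of the fibre. Since this is the top degree, the transfer from the ordered configuration space is onto.

The diagonal of $V\times V$ has codimension five, so the coefficient system on ordered configurations extends to a system $\cA$ on $V\times V$. Finally, $(O,\partial_-V)$ has no cohomology in degrees $3$ and $4$, so it makes no difference in degree $4$ whether we work relative to the diagonal. Each step is natural in $O$.
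\end{proof}

\section{Loops of discs, sphere subgroups, and handle slides}\label{sec:model}

Replacing $M$ by $M_0$, we assume from now on that $M$ has boundary. Then $M_g$ is the boundary connected sum of $M$ with $g$ punctured copies of $S^2\times S^2$.

\subsection{Loops of linked discs}\label{subsec:loops}

Choose disjoint half-balls $b_1,\dots,b_g$ along the component of $\partial M$ at which we stabilise. In $b_i$ choose 2-discs $d_i$ and $d_i'$ meeting transversely in one interior point. Define disjoint neat discs in $M\times I$ by
\[D_i:=(\partial d_i\times[0,\tfrac23])\cup(d_i\times\{\tfrac23\}),\qquad
\Delta_i:=(\partial d'_i\times[\tfrac13,1])\cup(d'_i\times\{\tfrac13\}),\]
and let $D$ and $\Delta$ be their unions. Put $J:=[0,\frac14]$ and $V:=(M\times J)\cup\nu D$. This is a cobordism with $g$ trivial 2-handles, from $\partial_-V:=(M\times\{0\})\cup(\partial M\times J)$ to $\partial_+V=M_g$.

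The summand of $M_g$ over $b_i$ has as its two factors a meridian $\mu_i$ of $D_i$ and a meridian $S_i$ of $\Delta_i$. The $\mu_i$ are the belt spheres of $V$. Attaching 3-handles to $V$ along the $S_i$ gives $M\times I$, and their cocores are the $\Delta_i$. So we identify the exterior of $\Delta$ with $V$, and the exterior of $D\sqcup\Delta$ with $M_g\times I$. Let $r\colon M_g\to M$ be the projection.

Let $b_i'\subseteq b_i$ be a half-ball that is a regular neighbourhood of the union of $d_i'$, a radius of $d_i$, and an arc from the end of this radius to $\partial M$. Let $M^\circ$ be the closure of $M\sm\bigcup b_i'$, and let $\alpha:=M^\circ\cap\bigcup\partial d_i$, a collection of trivial arcs. Then $M^\circ\times I$ misses $\Delta$.

The pair $(M\times I,D)$ is obtained from its intersection with $M^\circ\times I$, and also from $(M^\circ\times J,\alpha\times J)$, by attaching a collar along part of the boundary. In particular
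\begin{equation}\label{eq:slab}
\Emb^{\fr}(\alpha\times J,M^\circ\times J)\xrightarrow{\ \simeq\ }\Emb^{\fr}(D,M\times I).
\end{equation}

Let $\cX:=\Emb^{\fr}(D\sqcup\Delta,M\times I)$. Shrinking the collar over $b_i'$ gives a self-embedding of $M\times I$ that is supported in $b_i\times I$, preserves $D_i$, and misses $\Delta_i$. Conjugation by it gives a homotopy section of the map that forgets $\Delta_i$. This section commutes with forgetting any other component. We define three endomorphisms of $\pi_1\cX$.
\begin{itemize}
\item $\rho_i$ forgets $\Delta_i$ and then applies this section.
\item $\rho_i'$ is the same with the roles of $D_i$ and $\Delta_i$ exchanged.
\item $\kappa_i$ forgets both discs, pushes the loop off $b_i\times I$, and restores them.
\end{itemize}
Endomorphisms with different indices commute.

Let $\Pi_g\subseteq\pi_1\cX$ consist of the loops that become trivial on forgetting $D$, and also on forgetting $\Delta$. The three endomorphisms preserve $\Pi_g$. By isotopy extension, a loop in $\cX$ has a monodromy, which is a diffeomorphism of the exterior $M_g\times I$ fixing its whole boundary. This defines a homomorphism with central image
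\[\Phi\colon\Pi_g\longrightarrow P(M_g).\]

Pushing off a new half-ball gives maps $\Pi_g\to\Pi_{g+1}$ compatible with $\Phi$. We write $\im\Phi\subseteq P_\infty(M)$ for the union of the images. Note that $M_h\times I$ is the exterior of the first $h$ pairs. So the subgroup $\im\Phi$ defined using $M_h$ in place of $M$ is contained in the one defined using $M$.

\subsection{The trace}

There is a second description of $\Pi_g$. Let $\cE_g$ be the topological monoid of pairs $(e,p)$, where $e\colon V\to V$ is an embedding and a homotopy equivalence, and $p$ is an isotopy in $M\times I$ from $e$ to the inclusion. Both are fixed on $\partial_-V$. Let $\cG_g\subseteq\cE_g$ consist of the pairs in which $e$ is a diffeomorphism. Then $B\cG_g$ is the space of submanifolds of $M\times I$ that are isotopic to $V$.

Restriction to $D$ identifies $\cE_g$ with some components of the homotopy fibre of
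\[\cX\longrightarrow\Emb^{\fr}(D,M\times I)\times\Emb^{\fr}(\Delta,M\times I).\]
This map is onto on homotopy groups because of the sections. So $\pi_1\cE_g=\Pi_g$, and in particular $\Pi_g$ is abelian. Isotopy extension gives an exact sequence
\begin{equation}\label{eq:les}
\pi_1\cG_g\longrightarrow\Pi_g\xrightarrow{\ \Phi\ }P(M_g)\longrightarrow\pi_0\cG_g\longrightarrow\pi_0\cE_g .
\end{equation}
The group $\pi_0\cG_g$ acts on this sequence by conjugation. On $P(M_g)$ it acts through diffeomorphisms of $M_g$ that induce the identity on $\pi$.

Let $\cF\simeq\bigvee^g(S^2\wedge\Omega M_+)$ be the homotopy fibre of $V\to M\times I$. The module $H:=\pi_2\cF\cong H_2(V,\partial_-V;\Z\pi)$ is free, with a basis $e_1,\dots,e_g$ given by the handles. An element of $\cE_g$ is an automorphism of $V$ as a retractive space over $M$, so there is a map $B\cE_g\to B\GL_g(R)$. On $\Pi_g$ it induces the first two maps in
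\begin{equation}\label{eq:trace}
\Pi_g\longrightarrow\Hom_{\Z\pi}(H,\pi_3\cF)\longrightarrow\Mat_g(\fm)\longrightarrow T(M).
\end{equation}
The last map is the trace, and we write $\tr$ for the composite.

By Lemma~\ref{lem:calculus}, the first map is onto, and its kernel is the image of $\beta$ for $O=V\sm\partial_+V$. The same lemma shows that $\pi_0\cE_g\to\GL_g(\Z\pi)$ has trivial kernel. The second map in~\eqref{eq:trace} is induced by $\pi_3\cF\to\pi_3^s\cF=\fm^g$. By the EHP sequence, this last map is onto and its kernel is generated by Whitehead products of elements of $H$.

Finally, with a universal sign,
\begin{equation}\label{eq:torsion}
r_*s\,\Phi(x)=\pm\,\partial(\tr x)\in\cP(M).
\end{equation}
This is how $\partial$ is constructed in~\cite{Wald}. Indeed, $B\cG_g$ is a space of partitions with $g$ handles of index $2$, the space $B\cE_g$ maps to the corresponding space of partitions up to homotopy equivalence, and $\partial$ is the limit under suspension of the connecting maps in~\eqref{eq:les}. Equivalently, if $e_t$ represents $x$, then~\eqref{eq:torsion} expresses the additivity of the smooth torsion of~\cite{DWW} for the decomposition of $V$ into $e_t(V)$ and the complementary $h$-cobordism.

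\subsection{The subgroup carried by a sphere}

Let $\mathbf S$ be a union of disjoint framed spheres in $M_g$ whose removal does not change the fundamental group. Choose a connected codimension zero submanifold $K\subseteq M_g\sm\nu\mathbf S$ whose fundamental group maps onto $\pi$. Joining it to $\nu\mathbf S$ by arcs gives a copy of $K^+$ in $M_g$. Let $\Lambda(\mathbf S)\subseteq P(M_g)$ be the image of $L(K^+)$.

This subgroup does not depend on the choices. Any $K^+$ can be isotoped into the one obtained from $K=M_g\sm\nu\mathbf S$, and the induced map on $L$ is onto by Lemma~\ref{lem:L}. That lemma also shows that $\Lambda(\mathbf S)$ is the product of the subgroups carried by the components of $\mathbf S$.

If $S'\#S''$ is obtained by tubing together two components of $\mathbf S$, then
\begin{equation}\label{eq:tube}
\Lambda(S'\#S'')\subseteq\Lambda(S')\Lambda(S'').
\end{equation}
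To see this, take $K$ disjoint from the tube. Then $K\natural\nu(S'\#S'')$ lies in $K\natural\nu S'\natural\nu S''$. When 3-handles are attached along $S'$ and $S''$, the tubed sphere bounds a ball missing $K$. So the inclusion carries the first group $L$ into the second.

Let $\Lambda\subseteq P_\infty(M)$ be generated by all the $\Lambda(\mu_i)$ and $\Lambda(S_i)$.

\begin{remark}\label{rem:slab}
The submanifold $M^\circ\sm\nu\alpha\subseteq M_g$ is a copy of $K^+$ for $\mathbf S=\bigcup\mu_i$, and its inclusion in $M^\circ$ is the embedding $K^+\to K$. So a pseudo-isotopy of $M^\circ\sm\nu\alpha$ that becomes trivial in $P(M^\circ)$ lies in $\Lambda$. This applies to the monodromy of any loop in the left hand side of~\eqref{eq:slab}.
\end{remark}

\begin{lemma}\label{lem:Lambda}
We have $\Lambda\subseteq\im\Phi$. Moreover, $s$ maps $\Lambda$ isomorphically onto the kernel of $r_*\colon\cP_\infty(M)\to\cP(M)$.
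\end{lemma}

\begin{proof}
Let $\lambda\in L(K^+)$, where $K^+\subseteq M_g$ and $K$ contains $\partial M_g$. We apply the constructions above to $K$ and $K^+$, with a single new pair of discs.

By Lemma~\ref{lem:Ktheory}(2), there is $y\in\ker(T(K^+)\to T(K))$ with $\pm\partial y=s\lambda$. Choose $x\in\Pi_1(K^+)$ with trace $y$. Subtracting its image under $K^+\to K\to K^+$, we may assume that $x$ becomes trivial in $\Pi_1(K)$. Then both $\Phi(x)$ and the stabilisation of $\lambda$ lie in $L((K_1)^+)$. By~\eqref{eq:torsion} they have the same image under $r_*s$. This map is injective on $L((K_1)^+)$ by Lemma~\ref{lem:L}, so $\lambda\in\im\Phi$.

In particular $\Lambda$ is central. Since $M_g\simeq M\vee\bigvee^{2g}S^2$, Lemmas~\ref{lem:Ktheory} and~\ref{lem:L} show that $s$ takes the groups $\Lambda(\mu_i)$ and $\Lambda(S_i)$ isomorphically to the distinct summands of $\ker r_*$.
\end{proof}

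\subsection{Handle slides}

A loop of attaching circles for $V$ has a monodromy, which is a diffeomorphism of $V$ fixing $\partial_-V$. Let $i\ne j$. Regard the $i$th handle as attached last, and move its attaching circle along an arc, across the sphere $S_j$, and back. We call the monodromy of this loop a \emph{slide}.

A slide replaces $D_i$ by $D_i$ tubed to a copy of $S_j$. On $M_g$ it replaces $S_i$ by a tubed sum $S_i\#S_j$, and $\mu_j$ by a tubed sum $\mu_j\#\mu_i$. It fixes the other spheres up to isotopy.

\begin{lemma}\label{lem:slides}
Every elementary matrix with off-diagonal entry in $\pm\pi$ is induced by a slide. Slides lift to $\pi_0\cG_g$, and their action preserves $\Lambda$.
\end{lemma}

\begin{proof}
The arc and the orientation of $S_j$ determine the entry. The sphere $S_j$ bounds a 3-ball in $M\times I$ that misses $D$. So the new core discs are isotopic to $D$ in $M\times I$, as framed discs since $\pi_2\mathrm{SO}(3)=0$. This gives the lift. The last statement follows from~\eqref{eq:tube}, since the inverse of a slide is a slide.
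\end{proof}

\section{The trace formula}\label{sec:trace}

Call $x\in\Pi_g$ \emph{negligible} if $\Phi(x)\in\Lambda$. The negligible loops form a subgroup, which is invariant under slides by Lemma~\ref{lem:slides}. We write $\Pi_g$ additively. For $x\in\Pi_g$, let $x_i\in\Pi_g$ be obtained by forgetting all the discs except $D_i$ and $\Delta_i$, and then restoring the others. That is, $x_i=\prod_{j\neq i}\kappa_j\,x$.

\begin{proposition}\label{prop:diagonal}
For every $x\in\Pi_g$, the loop $x-\sum_ix_i$ is negligible.
\end{proposition}

\begin{proof}
Suppose first that $y\in\Pi_g$ becomes trivial on forgetting both $D_i$ and $\Delta_i$. We claim that $\rho_iy$ and $\rho_i'y$ are negligible.

After $\Delta_i$ is forgotten, $y$ is homotopic to a loop in which only $D_i$ moves. This motion takes place in the exterior $M'\times I$ of the other pairs, where $M'\cong M_{g-1}$. The $i$th pair is in standard position in $M'\times I$. By~\eqref{eq:slab} for $M'$, the loop $\rho_iy$ is supported in $(M')^\circ\times J$. Its monodromy lies in $\Lambda(\mu_i)$ by Remark~\ref{rem:slab}.

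For $\rho_i'y$, turn the picture over. The monodromy is supported in $K^+\times J'$, where $J'$ is an interval near the top and $K^+$ is formed using the meridian $S_i$ of $\Delta_i$. It fixes the whole boundary, and it becomes isotopic to the identity relative to the boundary in $K\times J'$. So it lies in $\Lambda(S_i)$. This proves the claim.

Now take any $x$, and put $y:=(1-\kappa_i)x$. Then
\[x=\kappa_ix+\rho_i'y+\rho_i(1-\rho_i')y+\omega_ix,\qquad \omega_i:=(1-\rho_i)(1-\rho_i')(1-\kappa_i).\]
The two middle terms are negligible by the claim. The loop $\omega_ix$ becomes trivial on forgetting either one of $D_i$ and $\Delta_i$. Doing this for each $i$ in turn gives, modulo negligible loops,
\[x\equiv\sum_{\mathcal I\subseteq\{1,\dots,g\}}x_{\mathcal I},\qquad x_{\mathcal I}:=\prod_{i\in\mathcal I}\omega_i\prod_{i\notin\mathcal I}\kappa_i\;x .\]

The term $x_{\mathcal I}$ comes from a loop of the $2|\mathcal I|$ discs indexed by $\mathcal I$ that becomes trivial on forgetting any one disc. Each forgetful map has a section that commutes with the other forgetful maps. Taking homotopy fibres in one direction at a time, we can therefore lift this loop to the total homotopy fibre of the cube of sublinks. By~\eqref{eq:GK}, $x_{\mathcal I}=0$ if $|\mathcal I|\ge2$.

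Clearly $x_\emptyset=0$. Finally $x_{\{i\}}=x_i$, because the restriction of $x$ to the $i$th pair already becomes trivial on forgetting either disc.
\end{proof}

\begin{proposition}\label{prop:trace}
There is a homomorphism $\tau\colon T(M)\to P_\infty(M)/\Lambda$ such that $\Phi(x)\equiv\tau(\tr x)$ modulo $\Lambda$, for all $g$ and all $x\in\Pi_g$.
\end{proposition}

\begin{proof}
We may assume that $g\ge2$. We show that $\Phi$, taken modulo $\Lambda$, descends along each of the three surjections in~\eqref{eq:trace}. The resulting maps for different $g$ agree.

\emph{Step 1.} Let $e_1^*,\dots,e_g^*$ be the dual basis of $H^*=H^2(V,\partial_-V;\Z\pi)$. By Lemma~\ref{lem:calculus} and the K\"unneth theorem, the kernel of the first map is generated by the loops
\[\beta(e_j^*,e_k^*;z):=\beta\big((e_j^*\times e_k^*)\otimes z\big),\]
where $z$ lies in a stalk of $\cA$. The expression $\beta(\xi,\xi';z)$ is additive in $\xi$ and in $\xi'$.

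Let $O_i$ be a neighbourhood of $\partial_-V\cup D_i$. If $j\ne k$, then $e_j^*\times e_k^*$ restricts to zero on every $O_i\times O_i$. By the naturality of $\beta$, the loop $x=\beta(e_j^*,e_k^*;z)$ has $x_i=0$ for all $i$. It is negligible by Proposition~\ref{prop:diagonal}.

Negligibility is invariant under slides, so the same argument applies to the handle decomposition obtained by a slide. For a suitable slide, the dual basis contains both $e_j^*$ and $e_j^*+e_k^*$. Hence
\[\beta(e_j^*,e_j^*;z)=\beta(e_j^*,e_j^*+e_k^*;z)-\beta(e_j^*,e_k^*;z)\]
is negligible as well.

\emph{Step 2.} We now have a homomorphism $\overline\Phi\colon\Hom_{\Z\pi}(H,\pi_3\cF)\to P_\infty(M)/\Lambda$, whose kernel is invariant under slides. Define the $i$th \emph{diagonal entry} of $\varphi\colon H\to\pi_3\cF$ to be the image of $\varphi(e_i)$ under the collapse of $\cF$ onto its $i$th wedge summand.

Suppose that all the diagonal entries vanish, and let $x$ be a lift of $\varphi$. Then each $x_i$ lies in the kernel treated in Step~1. So $\overline\Phi(\varphi)=0$ by Proposition~\ref{prop:diagonal}.

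For $\xi\in H^*$ and $v\in\pi_3\cF$, write $\xi\otimes v$ for the homomorphism $\xi(-)v$. If $j\neq k$ and $h,h'\in\pi$, then $\xi\otimes[he_j,h'e_k]$ has no diagonal entries, so $\overline\Phi$ kills it for every $\xi$. Applying a slide, $\overline\Phi$ also kills $\xi\otimes[he_j,h'(e_j+e_k)]$. Subtracting, it kills $\xi\otimes[he_j,h'e_j]$. These elements generate the kernel of the second map in~\eqref{eq:trace}.

\emph{Step 3.} The induced homomorphism on $\Mat_g(\fm)$ kills the off-diagonal matrices and their conjugates by slides. Let $\epsilon_{ij}$ denote the matrix units. For $i\ne j$, $a\in\pi$ and $m\in\fm$, we have
\[(1+a\epsilon_{ij})\,m\epsilon_{ji}\,(1-a\epsilon_{ij})=m\epsilon_{ji}-ama\,\epsilon_{ij}+am\,\epsilon_{ii}-ma\,\epsilon_{jj}.\]
So $am\,\epsilon_{ii}$ and $ma\,\epsilon_{jj}$ have the same image. Taking $a=1$ shows that the image of a matrix depends only on the sum of its diagonal entries. General $a$ then gives the relations defining $T(M)$.
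\end{proof}

\section{The proof of the smooth stable theorem}\label{sec:proof}

We first show that $\im\Phi$ contains the kernel of $\Sigma$. We then determine the relations satisfied by $\tau$. Let $G$ be the group of diffeomorphisms of $V$ fixing $\partial_-V$, and let $j\colon P(M_g)\to\pi_0G$ insert a pseudo-isotopy in a collar on $M_g$.

\begin{lemma}\label{lem:circles}
Let $U\in P(M_g)$. If $j(U)$ is the monodromy of a loop $\ell$ of framed attaching circles in $M$, then $U\in\im\Phi$ in $P_\infty(M)$.
\end{lemma}

\begin{proof}
Since $j(U)$ acts trivially on $H$, a marked point on each circle traces a null-homotopic loop in $M$. Rotating the parametrisation of a circle once does not change the monodromy, because the rotation extends over the handle. It changes the loop of frames at the marked point by the generator of $\pi_1\mathrm{SO}(4)$. We may therefore assume that $\ell$ is stationary near the marked points. By general position it is then a loop of framed embeddings of $\alpha$ in $M^\circ$.

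Extend $\ell$ to an ambient isotopy of $M^\circ$. Its trace $\gamma$ on $M^\circ\times J$, extended by the identity, represents $j(U)$. Since $U$ is supported away from $D$, the framed discs $\gamma(D)$ are isotopic to $D$ in $V$, and hence in $M\times I$. By~\eqref{eq:slab} they are isotopic to $D$ inside $M^\circ\times J$.

So an isotopy of $M^\circ\times J$, relative to its boundary, changes $\gamma$ into a pseudo-isotopy $\lambda$ of $M^\circ\sm\nu\alpha$. This is trivial in $P(M^\circ)$, because $\gamma$ is the trace of an isotopy. Thus $\lambda\in\Lambda$ by Remark~\ref{rem:slab}, and $j(\lambda)=j(U)$.

It follows that $U\lambda^{-1}$ is the monodromy of a loop in $\Emb^{\fr}(D,V)$. By~\eqref{eq:slab}, this loop is the product of a loop supported in $M^\circ\times J$ and a loop that is trivial in $\Emb^{\fr}(D,M\times I)$. The first has monodromy in $\Lambda$, and the second lies in $\Pi_g$. Lemma~\ref{lem:Lambda} completes the proof.
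\end{proof}

\begin{proposition}\label{prop:kerSigma}
If $F\in P_\infty(M)$ and $\Sigma(F)=0$, then $F\in\im\Phi$.
\end{proposition}

\begin{proof}
By the last paragraph of Section~\ref{subsec:loops}, we may assume that $F\in P(M)$. We may also assume that $F$ is the identity over the half-balls $b_i$. Apply Lemma~\ref{lem:eyes}, identifying the fibre of $V_t$ at $t=0$ with $V$, and $B_0$ with $\bigcup S_i$.

Push the spheres $B_t$ slightly into the interior of $V_t$. The monodromy of $V_t$ is the identity near the union of $\partial_-V$, the arcs, and the pushed-in spheres. The complement of a regular neighbourhood of this union is a collar on $M_g$. So the monodromy is $j(U)$ for some $U\in P(M_g)$. It is also the monodromy of $a_t$, so $U\in\im\Phi$ by Lemma~\ref{lem:circles}.

Now attach 2-handles to the top of $Z_t$ along the belt circles of its 3-handles, undoing those surgeries. Call the resulting bundle $\overline V_t$, and its fibre $\overline V$. We compute the monodromy in two ways.

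A 3-handle and its dual 2-handle together form a copy of $D^3\times S^2$. Hence $\overline V_t$ is the result of surgery on $V_t$ along the pushed-in spheres $B_t$. This does not affect the collar on $M_g$, so the monodromy is $U$, inserted in a collar on $\partial_+\overline V=M_g$.

On the other hand, $\overline V_t$ is obtained from $Z_t$ by attaching 2-handles along a family of circles. So its monodromy is the product of the stabilisation of $F$, inserted in that collar, and the monodromy of a loop of attaching circles.

The fibre $\overline V$ is a copy of $V$, with belt spheres $S_i$. The resulting identification of upper boundaries is a diffeomorphism $w$ of $M_g$ that is supported over the $b_i$ and exchanges $\mu_i$ with $S_i$, up to orientation. Lemma~\ref{lem:circles}, applied to $\overline V$, gives
\[F^{-1}U\in w_*(\im\Phi).\]

It remains to see that $w_*$ maps $\im\Phi$ into itself. It preserves $\Lambda$. By Proposition~\ref{prop:trace}, any element of $\im\Phi$ is congruent modulo $\Lambda$ to the monodromy of a loop that involves only the $(g+1)$st pair and avoids the first $g$ half-balls. Such a monodromy is fixed by $w_*$.
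\end{proof}

\begin{proposition}\label{prop:relations}
The homomorphism $\tau$ vanishes on the kernel of $\partial\colon T(M)\to\cP(M)$.
\end{proposition}

\begin{proof}
Let $B\cG$ be the homotopy colimit of the $B\cG_g$, and let $T_0$ be the image of
\[\pi_2B\cG\longrightarrow\pi_2B\GL(R)\longrightarrow T(M).\]
By~\eqref{eq:les} and Proposition~\ref{prop:trace}, $\tau$ vanishes on $T_0$. We show that $T_0$ contains the generators listed in Lemma~\ref{lem:Ktheory}(1).

Let $u\colon S^2\to M$ be a map. The bundle $u^*TM$ splits as the sum of a 2-plane bundle and a trivial 2-plane bundle. Choose small discs $d'_z$, for $z\in S^2$, centred at $u(z)$ and tangent to the first summand. The exteriors of the corresponding discs $\Delta_z$ give an element of $\pi_2B\cG_1$. Since the normal planes are trivialised, these exteriors form the family of retractive spaces $M\vee_{u(z)}S^2$, with no twisting of the sphere. Its class in $T(M)$ is $\pm u\cdot1$.

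For the image of $\chi$, let $\Gamma\subseteq\pi_1B\cG$ be the preimage of $E$. By Lemma~\ref{lem:slides} it maps onto $E$. Recall that $\pi_0\cE_g\to\GL_g(\Z\pi)$ has trivial kernel. So~\eqref{eq:les} gives an extension
\[1\longrightarrow P_\infty(M)/\im\Phi\longrightarrow\Gamma\longrightarrow E\longrightarrow1 .\]
An element $\gamma\in\Gamma$ acts on $P_\infty(M)$ through a diffeomorphism that induces the identity on $\pi$. Therefore $\Sigma(\gamma_*F)=\Sigma(F)$ for every $F$. By Proposition~\ref{prop:kerSigma}, $\gamma_*F\cdot F^{-1}\in\im\Phi$, so the extension is central.

The Steinberg group $\St(\Z\pi)$ is the universal central extension of $E$. Hence $\St(\Z\pi)\to E$ factors through $\Gamma$. The map
\[H_3(\St(\Z\pi))=\pi_3(BE^+)\longrightarrow H_3(E)\]
is onto by the Hurewicz theorem, since $BE^+$ is simply connected. So $H_3(\Gamma)\to H_3(E)$ is onto.

Compare the Hopf sequence of the covering space of $B\cG$ corresponding to $\Gamma$ with~\eqref{eq:hopf}. By naturality, the composite $H_3(\Gamma)\to H_3(E)\to T(M)$ factors through $H_0(\Gamma;\pi_2B\cG)$. Thus $T_0$ contains the image of $\chi$.
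\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Surjectivity follows from~\eqref{eq:HW} and Singh's realisation theorems~\cite[Theorems~D and~E]{Singh}, applied to each $M_g$.

Suppose that $F\in P_\infty(M)$ and $s(F)=0$. Then $\Sigma(F)=0$, so $F=\Phi(x)$ for some $x$, by Proposition~\ref{prop:kerSigma}. Equation~\eqref{eq:torsion} gives $\partial(\tr x)=0$. By Propositions~\ref{prop:trace} and~\ref{prop:relations}, $F\in\Lambda$. Since $s$ is injective on $\Lambda$ by Lemma~\ref{lem:Lambda}, $F$ is trivial.
\end{proof}

\section{The topological stable pseudo-isotopy theorem}\label{sec:top}

As before we replace $M$ by $M_0$, so that stabilisation takes place at a boundary component $S^3$. Until the proof of Theorem~\ref{thm:top}, $M$ is smoothable. All smooth structures are standard near $\partial M$.

A \emph{concordance} from a smooth structure $\sigma$ on $M$ to another, $\sigma'$, is a smooth structure on $M\times I$ that is a product near the boundary and has these two ends. We use Kirby--Siebenmann theory in dimension five~\cite[Essays~I and~IV]{KS}.
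\begin{itemize}
\item The only obstruction to the existence of a concordance lies in $H^3(M,\partial M;\Z/2)$.
\item Two concordances with the same ends have a difference class in $H^2(M,\partial M;\Z/2)$. They are isotopic relative to the boundary if it vanishes, and every class occurs.
\end{itemize}

Call a concordance $\Xi$ starting at $\sigma$ \emph{tame} if, for some $k$, there is a diffeomorphism
\[(M_k\times I)_{\sigma\times I}\longrightarrow(M_k\times I)_\Xi\]
that is a pseudo-isotopy and is trivial in the topological group $P(M_k)$. A concordance pulled back from a product by the trace of an isotopy is tame. Tameness is preserved by concatenation, and by isotopy relative to the boundary.

\begin{lemma}\label{lem:local}
Let $Q\subseteq M$ be a compact, simply connected, topological submanifold of codimension zero that contains the boundary sphere. A concordance that is a product outside a compact subset of $\mathring Q\times I$ is tame.
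\end{lemma}

\begin{proof}
Choose a compact connected submanifold $Y\subseteq Q$, smooth for the initial structure, that contains the boundary sphere and outside which the concordance is a product. The concordance makes $Y\times I$ a smooth $s$-cobordism. By the stable $s$-cobordism theorem~\cite{Quinn83}, it is smoothly a product after stabilisation.

The product structure is a topological pseudo-isotopy supported in a stabilisation of $Q$. It is isotopic to the identity by the Perron--Quinn theorem~\cite{Perron,Quinn86,GGHKP}.
\end{proof}

\begin{proposition}\label{prop:tame}
Every concordance is tame.
\end{proposition}

\begin{proof}
Let $\Xi$ be a concordance from $\sigma$ to $\sigma'$. Choose nested closed collars $Q^0\subset Q^1\subset Q^2$ on the boundary sphere, and a point $p$ in the interior of $Q^0$. Write $Q^i_k\subseteq M_k$ for their stabilisations.

\emph{Step 1: a sliced structure.} A smooth structure on $(M\sm p)\times I$ is \emph{sliced} if the projection to $I$ is a submersion. Since $M\sm p$ is connected and noncompact, immersion theory classifies sliced structures by lifts of the tangent microbundle of $M\sm p$ to $B\OO(4)$; see~\cite{Lashof} and~\cite[Essay~V]{KS}.

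The map $\TOP(4)/\OO(4)\to\TOP/\OO$ is 5-connected~\cite[Theorem~8.7A]{FQ}. So the stable lift determined by $\Xi$ compresses to such a lift, relative to the boundary. We obtain a sliced structure $\theta=(\theta_t)$ on $(M\sm p)\times I$ that agrees with $\Xi$ near the boundary and has zero difference class with it. Compare~\cite[Corollaire~1.3]{Perron}.

\emph{Step 2: subdivision.} Lift $\partial/\partial t$ to a $\theta$-smooth vector field that is vertical near $\partial M\times I$. Its flow exists for a uniform short time near the compact set $\overline{M\sm Q^1}$. Apply topological isotopy extension~\cite{EK} to this flow. We get times $0=t_0<\dots<t_n=1$ and isotopies $h^i_t$ of $M$, for $t\in[t_i,t_{i+1}]$. Each starts at the identity, fixes $Q^0$ and a neighbourhood of $\partial M$, and satisfies
\[(h^i_t)^*\theta_t=\theta_{t_i}\quad\text{near }\overline{M\sm Q^1}.\]
Put $h_i:=h^i_{t_{i+1}}$.

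The part of $\theta$ over $[t_i,t_{i+1}]$ is isotopic, relative to the boundary, to the concatenation of two sliced structures. The first is $(h^i_t)^*\theta_t$, which is constant outside $Q^1$. The second runs from $h_i^*\theta_{t_{i+1}}$ to $\theta_{t_{i+1}}$, by pulling back $\theta_{t_{i+1}}$ along the reversed isotopy.

\emph{Step 3: filling in the puncture.} For each $i$, choose a compact connected neighbourhood $Y\subseteq Q^0$ of $p$ that contains the boundary sphere and has $\theta_{t_i}$-smooth boundary. Its Kirby--Siebenmann invariant equals that of $M$, and so vanishes. By the sum-stable smoothing theorem~\cite[Section~8.6]{FQ}, $Y$ is stably smoothable relative to its boundary.

So for some $k$ there are smooth structures $\widehat\theta_i$ on $M_k$ that agree with $\theta_{t_i}$ outside $Q^0_k$. We take $\widehat\theta_0=\sigma$ and $\widehat\theta_n=\sigma'$.

The structures $\widehat\theta_i$ and $h_i^*\widehat\theta_{i+1}$ agree outside $Q^1_k$. Since $H^3(Q^1_k,\partial Q^1_k;\Z/2)=0$, they are joined by a concordance that is a product outside $Q^1_k$. It is tame by Lemma~\ref{lem:local}. The reversed isotopy $h^i$ gives a tame concordance from $h_i^*\widehat\theta_{i+1}$ to $\widehat\theta_{i+1}$. Concatenating all of these gives a tame concordance $\widehat\Xi$ from $\sigma$ to $\sigma'$ on $M_k$.

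\emph{Step 4: comparison.} Outside $Q^2_k$, the concordance $\widehat\Xi$ agrees with the structure isotopic to $\theta$ that was described in Step~2. Hence the difference class of $\widehat\Xi$ and $\Xi$ comes from $H^2(Q^2_k,\partial Q^2_k;\Z/2)$. Realise it by a concordance from $\sigma'$ to itself that is supported in $Q^2_k$. This is tame by Lemma~\ref{lem:local}. Its concatenation with $\widehat\Xi$ is isotopic to $\Xi$, so $\Xi$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
We may assume that the pseudo-isotopy $F$ is a product near $M\times\{1\}$. Apply Proposition~\ref{prop:tame} to $F^*(\sigma\times I)$, where $\sigma$ is the given smooth structure. After stabilisation, we get a topologically trivial pseudo-isotopy $F'$ such that $FF'$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top} and Corollary~\ref{cor:gabai}]
Suppose first that $M$ is smooth. The map $P^{\Diff}_\infty(M)\to P^{\TOP}_\infty(M)$ is onto by Theorem~\ref{thm:smoothing}. Its composite with suspension is bijective by Theorem~\ref{thm:smooth}, since $\cP$ is the same in both categories. So both maps are bijective. If $\Sigma(F)=0$, then $F$ is stably isotopic to some $\Phi(x)$ by Proposition~\ref{prop:kerSigma}, and $\Phi(x)$ is the identity at the top.

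In general, let $M^-\subseteq M$ be the complement of an open collar on the boundary sphere, and let $p$ be an interior point of this collar. By~\cite[Theorem~8.2]{FQ}, $M\sm p$ is smoothable. Choose a compact connected smooth submanifold $M'\subseteq M\sm p$ that contains $M^-$ and the boundary sphere. The inclusion $M^-\to M$ induces isomorphisms on $P$ and on $\cP$, and it factors through $M'$.

Represent $F\in P(M)$ on $M^-$. If $s(F)$, respectively $\Sigma(F)$, vanishes, then it vanishes on $M^-$ and hence on $M'$. The conclusion for $M'$ implies the conclusion for $M$. Likewise, every element of $\cP(M)$ comes from $\cP(M')$, and so is stably realised. Applying this to each $M_g$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:OPR}]
By~\cite[Theorem~A]{OPR}, there is a closed oriented smooth 4-manifold with a diffeomorphism $f$ that is topologically pseudo-isotopic to the identity, such that no stabilisation of $f$ is smoothly pseudo-isotopic to the identity. The topological pseudo-isotopy $F$ is chosen there to fix a ball. Let $F_k$ and $f_k$ be the stabilisations at this ball.

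By Theorem~\ref{thm:smoothing}, for some $k\ge1$ the pseudo-isotopy $F_k$ is isotopic to a smooth one, with top $f'$ say. The diffeomorphism $\varphi:=(f')^{-1}f_k$ is topologically isotopic to the identity. It is smoothly pseudo-isotopic to $f_k$, relative to a ball. So if a stabilisation of $\varphi$ is smoothly pseudo-isotopic to the identity, the same holds for some stabilisation $\psi$ of $f_k$, by $l\geq1$ new summands say.

We check that $\psi$ must be isotopic to $f_{k+l}$, which is a contradiction. It differs from $f_{k+l}$ by pushing the new summands around a framed loop, of class $h\in\pi$. It therefore acts on the free summands of $\pi_2$ given by the old and the new copies of $S^2\times S^2$ by $1$ and by $h$, respectively. Since $\psi$ is homotopic to the identity, $h=1$. What remains is at most a Dehn twist on the neck. This is isotopic to the identity, because $\#^lS^2\times S^2$ has a circle action with a 2-dimensional fixed set.
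\end{proof}

\section{Pseudo-isotopies of 5-manifolds}\label{sec:five}

Choose a handle decomposition of $N$, and let $N^{(2)}$ be the union of the handles of index at most two. The other handles have cocores of dimension at most two. So~\eqref{eq:CE} gives an exact sequence
\[\pi_1\CE\longrightarrow P(N^{(2)})\longrightarrow P(N)\longrightarrow1,\]
and there is a corresponding sequence for $\cP$. By~\cite{GKK} the two sequences have the same first term. It therefore suffices to prove Theorem~\ref{thm:five} for $N^{(2)}$.

A 5-dimensional 2-handlebody is the product of an interval and a 4-dimensional 2-handlebody. So we assume that $N=M\times I$, where $M$ has boundary, and we use the notation of Section~\ref{sec:model}.

Let $\iota\colon M_g\times I\to N$ be the inclusion of the exterior of $D\sqcup\Delta$. One suspension followed by $\iota$ defines a homomorphism
\[\Upsilon\colon P_\infty(M)\longrightarrow P(N),\qquad\text{with } s\Upsilon=r_*s.\]
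Each of the spheres $\mu_i$ and $S_i$ is unknotted in the 5-ball $b_i\times I$. For the corresponding $K^+$, with $K$ disjoint from the half-balls, the embedding $K^+\times I\to N$ therefore factors up to isotopy through $K\times I$. Hence $\Upsilon$ vanishes on $\Lambda$.

\begin{lemma}\label{lem:five}
If $F\in P(N)$ and $\Sigma(F)=0$, then $F$ lies in the image of $\Upsilon$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:eyes} to $N$. As in the proof of Lemma~\ref{lem:circles}, we may take $a_t$ to be a loop of framed arcs. In a 5-manifold, such a loop is determined by the elements of $\pi_2N$ that the arcs sweep out, by general position and because $\pi_2\mathrm{SO}(5)=0$. The monodromy adds these elements to the classes of the components of $B_0$, so they vanish. We may thus take $a_t$ to be constant.

The cobordism formed by the 2-handles is then $V\times I$. Its upper boundary
\[V'\cong N\#^g(S^2\times S^3)\]
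is obtained from $V$ by attaching 3-handles along the $\mu_i$. The belt 3-spheres $A_i$ of the 6-dimensional 2-handles are the unions of the cocores of $V$ with the cores of these 3-handles.

By the last assertion of Lemma~\ref{lem:eyes}, the loop $B_t$ can be made stationary on a small disc in each sphere, and disjoint from arcs joining these discs to $\partial_-V$. It then amounts to an element $x\in\pi_1\Emb^{\fr}(D,V')$. The pseudo-isotopy depends homomorphically on $x$. It is trivial if the discs stay geometrically dual to the $A_i$, for then the handles cancel in every fibre.

We claim that $x$ is the product of a loop of this kind and a loop in $V$. Let $A'_i$ be a parallel copy of $A_i$. Let $Y\subseteq V'$ be the union of $M^\circ\times J$, neighbourhoods of the $A_i'$, and neighbourhoods of arcs in $D_i$ from $A_i'\cap D_i$ to $\alpha\times J$. We take $Y$ disjoint from the $A_i$.

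Then $Y$ is obtained from $Y\cap V$ by attaching 3-handles parallel to those of $V'$. The pair $(Y\cap V,Y\cap D)$ is obtained from $(M^\circ\times J,\alpha\times J)$ by attaching standard ball pairs along faces. So~\eqref{eq:slab} holds with this pair on the left.

The loop $x$ has equivariant intersection numbers with the cocores of the 3-handles of $V'$, which form an element of $\pi_3(V',V)^g$. Pushing fingers across these cocores inside $Y$ gives a path with the same intersection numbers, from $D$ to some $D'\subseteq V$. Combined with $x$, this gives a path from $D'$ to $D$ whose intersection numbers are zero. By the connectedness assertion of Lemma~\ref{lem:calculus}, that path compresses into $V$.

Hence $D'$ is isotopic to $D$ in $V$, therefore in $M\times I$, and therefore by an isotopy supported in $Y\cap V$. So our first path closes up to a loop $y$ supported in $Y$, with the same intersection numbers as $x$. By Lemma~\ref{lem:calculus} again, $y^{-1}x$ compresses into $V$. This proves the claim.

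We may now assume that $x$ is a loop $D_t$ in $V$. Write $V=\nu_t\cup U_t$, where $\nu_t$ is a regular neighbourhood of $\partial_-V\cup D_t$ containing $B_t$. The $U_t$ form a bundle of $h$-cobordisms on $M_g$, with monodromy $U$ say. Then
\[Z_t=\big((\nu_t\times I)\cup_{B_t}\text{3-handles}\big)\cup(U_t\times I).\]
The framings trivialise the first bracket as a bundle. The second piece is the suspension of $U_t$, attached along a copy of $M_g\times I$ in the upper boundary $N$ of the first.

That copy is a bicollar of $\partial_+V$ in the result of surgery on $V'$ along $B_0$. The result of this surgery is $\overline V$ with 3-handles attached along the $\mu_i$, in the notation of Proposition~\ref{prop:kerSigma}. So the copy is embedded by $\iota\circ(w\times\mathrm{Id})$, for a diffeomorphism $w$ of $M_g$. Thus $F=\Upsilon(w_*U)^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
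Since $s\Upsilon=r_*s$ is onto by Theorem~\ref{thm:smooth}, so is $s\colon P(N)\to\cP(N)$. This recovers the surjectivity proved by Hatcher and Wagoner.

Suppose that $s(F)=0$. By Lemma~\ref{lem:five}, $F=\Upsilon(U)$ for some $U\in P_\infty(M)$, and then $r_*s(U)=0$. Theorem~\ref{thm:smooth} and Lemma~\ref{lem:Lambda} show that $U\in\Lambda$. Since $\Upsilon$ vanishes on $\Lambda$, the pseudo-isotopy $F$ is trivial.
\end{proof}

\end{document}
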